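\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\N}{\mathbf N}
\newcommand{\D}{\mathbf D}
\newcommand{\bS}{\mathbf S^1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
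\newcommand{\fH}{\mathfrak H}
\newcommand{\scrH}{\mathscr H}
\newcommand{\scrK}{\mathscr K}
\newcommand{\scrL}{\mathscr L}
\newcommand{\ot}{\otimes}
\newcommand{\ep}{\varepsilon}
\newcommand{\ti}{\widetilde}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Span}{span}

\begin{document}

\title[Unitary representations of Thompson's groups]{Decomposition of arbitrary unitary representations of R.~Thompson's groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every unitary representation of Thompson's group $F$, $T$ or $V$ splits canonically into summands indexed by a degree $n\in\{0,1,\dots,\infty\}$. We prove that the summand of infinite degree, if non-zero, weakly contains the regular representation. The summands of finite degree $n$ are described by an equivalence of categories, in terms of an explicit C*-algebra built from $n$ copies of the Cuntz algebra. Pythagorean representations have degree at most one, and for them we obtain the decomposition of Brothier and Wijesena with exact multiplicities in every dimension. We also classify up to weak equivalence the irreducible representations of $F$ that do not weakly contain the regular one, and show that the full C*-algebra of $V$ has exactly three maximal ideals.
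\end{abstract}

\maketitle

\section*{Introduction}

Richard Thompson's groups $F\subset T\subset V$ act on the Cantor space $\cC=\{0,1\}^{\N}$ by replacing prefixes \cite{CFP}. They are not of type I, so their irreducible unitary representations cannot reasonably be listed, and the subject has advanced through particular families. Many of these come from a construction of Jones \cite{Jones}. In the case studied by Brothier and Jones \cite{BJ}, two operators on a Hilbert space $\fH$ satisfying the \emph{Pythagorean identity}
\[A^*A+B^*B=\id_\fH\]
produce representations of the three groups on a larger space. These \emph{Pythagorean representations} (P-representations) are the restrictions of the representations of the Cuntz algebra $\cO=\cO_2$, under the embedding $V\subset\cO$ of Birget and Nekrashevych \cite{Birget,Nek}.

Brothier and Wijesena split a P-representation of $F$ into a diffuse and an atomic part \cite[Theorem A]{BW23}. They showed that the atomic part is a direct integral of monomial representations attached to points of $\cC$ when $\fH$ is separable, and a finite sum of such when $\fH$ is finite-dimensional. The diffuse part is \emph{Ind-mixing}: it contains no representation induced from a non-zero finite-dimensional representation of a subgroup \cite{BW25}.

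{\bf Outline of the article.}
We remove the hypothesis that the representation is Pythagorean. The key observation is that an arbitrary representation of $F$ carries a canonical spectral measure on the space of closed subsets of $(0,1)$. For a P-representation it is concentrated on sets with at most one point. We describe the part carried by sets with $n$ points, for every $n$, and prove that a representation which is not a finite sum of such parts weakly contains the regular representation $\lambda_F$. The groups $T$ and $V$ are treated at the same time.

{\bf Detailed content and main results.}
Let $G$ be $F$, $T$ or $V$, acting on $X=(0,1)$, $\R/\Z$ or $\cC$ respectively. A \emph{cell} is a non-empty open interval with dyadic endpoints if $G=F,T$, and a non-empty clopen set if $G=V$. A representation $\pi$ has \emph{degree at most $n$} if
\[(\pi(g_0)-1)(\pi(g_1)-1)\cdots(\pi(g_n)-1)=0\]
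whenever $g_0,\dots,g_n$ are compactly supported in pairwise disjoint cells. It is \emph{pure of degree $n$} if all its non-zero sub-representations have degree exactly $n$. Put $\cA=\cO\oplus C^*(\Z^2)$ and
\[\cA_n(F)=C^*(\Z^2)\ot\cA^{\ot n},\quad \cA_n(T)=\cA^{\ot n}\rtimes\Z/n\Z,\quad \cA_n(V)=\cO^{\ot n}\rtimes \mathrm{Sym}(n),\]
where the finite groups permute the factors and $\cA_0(T)=\cA_0(V)=\C$. A representation of $\cA_n(G)$ is \emph{admissible} if $G=V$, or if in each of the $n$ copies of $\cO$ the powers of the adjoints $s_0^*,s_1^*$ of the generators tend strongly to zero. We write $\prec$ for weak containment and $\kappa$ for any non-zero P-representation of $G$, for instance the Koopman representation. All choices of $\kappa$ are weakly equivalent.

\begin{letterthm}\label{theo:A}
Let $\pi$ be any unitary representation of $G=F,T,V$.
\begin{enumerate}
\item There is a decomposition $\pi=\pi_\infty\oplus\bigoplus_{n\geq0}\pi_n$, preserved by all intertwiners, in which $\pi_n$ is pure of degree $n$ and every non-zero sub-representation of $\pi_\infty$ weakly contains $\lambda_G$.
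\item The category of representations of $G$ that are pure of degree $n<\infty$ is equivalent to the category of admissible representations of $\cA_n(G)$, by explicit functors.
\item Exactly one of the following holds:
\[\lambda_G\prec\pi,\qquad\text{or}\qquad \pi\prec 1_G\oplus\kappa^{\ot N}\ \text{ for some }N.\]
The second case occurs if and only if $\pi$ has finite degree $n$. One can then take $N=2n+2$, $2n$, $n$ for $G=F,T,V$ respectively, and these values are optimal.
\end{enumerate}
\end{letterthm}

The diffuse--atomic decomposition extends to all representations of $F$. For a closed set $C\subset(0,1)$ let $F_C$ be its stabiliser, and let $F_C^0\subset F_C$ consist of the elements that are trivial near $C\cup\{0,1\}$.

\begin{letterthm}\label{theo:B}
Let $\pi$ be any unitary representation of $F$.
\begin{enumerate}
\item There is a canonical decomposition $\pi=\pi_d\oplus\pi_a$ where $\pi_d$ is Ind-mixing and
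\[\pi_a\cong\bigoplus_{C}\Ind_{F_C}^F\theta_C.\]
Here $C$ runs over representatives of the $F$-orbits of closed subsets of $(0,1)$, and $\theta_C$ is a representation of $F_C/F_C^0$. If $\lambda_F\not\prec\pi$, then only finite sets occur. If moreover $\pi$ acts on a separable space, then $\pi_a$ is a direct integral of irreducible monomial representations $\Ind_{F_C}^F\chi$.
\item If $\pi$ is irreducible and $\lambda_F\not\prec\pi$, then $\pi$ is weakly equivalent to a monomial representation $\Ind_{F_C}^F\chi$ with $C$ a finite set of dyadic rationals. The weak equivalence classes of such $\pi$ are in explicit bijection with
\[\bigsqcup_{n\geq0}(\bS)^2\times\Lambda^n,\qquad\text{where }\Lambda=(\bS\setminus\{1\})^2\sqcup\{*\}.\]
\end{enumerate}
\end{letterthm}

For P-representations the atomic part can be read from $(A,B)$. Put $A_0=A$, $A_1=B$, and $A_w=A_{x_k}\cdots A_{x_1}$ for a word $w=x_1\cdots x_k$. Let $U_w$ be the unitary asymptote of the contraction $A_w$ (see Section \ref{sec:pyth}). Write a \emph{ray} $p\in\cC$ as $p=p_k\cdot{}_kp$, with $p_k$ its prefix of length $k$, and set
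\[\Delta_p=\lim_kA_{p_k}^*A_{p_k},\qquad m(p)=\sup_k\ \rank\Delta_{{}_kp}.\]
The limit is a decreasing strong limit, and ranks are cardinals. A non-empty word is \emph{prime} if it is not a proper power, and a ray is \emph{aperiodic} if it is not eventually periodic.

\begin{letterthm}\label{theo:C}
Let $\sigma$ be the P-representation of $F$ given by a pair $(A,B)$ on an arbitrary Hilbert space.
\begin{enumerate}
\item The summand $\sigma_d$ is a diffuse P-representation and $\sigma_a\cong\bigoplus_p\Ind_{F_p}^F\theta_p$, where $p$ runs over representatives of the $F$-orbits in $\cC$ and $F_p$ is the stabiliser of $p$. If $p$ is aperiodic, then $\theta_p$ is the trivial representation of dimension $m(p)$. If $p=vw^\infty$ with $w$ prime, then
\[\theta_p(g)=U_w^{\log_2g'(p)/|w|}.\]
\item The following data, up to unitary equivalence, form a complete invariant of $\sigma$: the representation of $\cO$ on the diffuse part; the cardinals $m(p)$ for $p$ aperiodic; the unitaries $U_w$ for $w$ prime of length at least two; and the pair $(U_1\oplus1,1\oplus U_0)$.
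\item A unitary representation $\pi$ of $F$ is contained in some P-representation if and only if $(\pi(g)-1)(\pi(h)-1)=0$ for all $g,h\in F$ with disjoint supports in $\cC$.
\end{enumerate}
\end{letterthm}

For $V$ the classification up to weak equivalence is especially simple.

\begin{lettercor}\label{cor:D}
A non-zero unitary representation of $V$ either weakly contains $\lambda_V$ or is weakly equivalent to exactly one of
\[1_V,\qquad\kappa^{\ot n},\qquad1_V\oplus\kappa^{\ot n}\qquad(n\geq1).\]
The full C*-algebra $C^*(V)$ has exactly three maximal ideals. The corresponding quotients are $\C$, $\cO$ and $C^*_r(V)$.
\end{lettercor}

We do not classify the summands $\pi_\infty$. In finite degree, Theorem \ref{theo:A} reduces the classification up to unitary equivalence to the same problem for $\cA_n(G)$, which for $n\geq1$ is again not of type I.

{\bf Plan of the article.}
Section \ref{sec:prelim} fixes notation and lists the facts we quote. Section \ref{sec:decomp} treats infinite degree and constructs the spectral measure. Section \ref{sec:finite} classifies the representations of finite degree and completes the proofs of Theorems \ref{theo:A} and \ref{theo:B} and of Corollary \ref{cor:D}. Section \ref{sec:pyth} proves Theorem \ref{theo:C}.

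{\bf Comparison with earlier work.}
For P-representations, the splitting $\sigma_d\oplus\sigma_a$ and the list of possible atomic building blocks are due to Brothier and Wijesena \cite{BW23}. They later classified the P-representations with $\dim\fH<\infty$, and proved that the categories of diffuse P-representations of $F,T,V$ and of diffuse representations of $\cO$ coincide \cite{BW24,BW26}. That last theorem is the diffuse case in degree one of Theorem \ref{theo:A}(2). In \cite{BW24} they announce work in progress on the atomic infinite-dimensional case, and note that little is known outside the Pythagorean class. Atomic representations of $\cO$ itself were analysed in \cite{DHJ}.

The closest antecedents of Theorem \ref{theo:A}(3) concern actions rather than representations. They are the work of Le Boudec and Matte Bon on uniformly recurrent and confined subgroups \cite{LBMB18,LBMB20}, and Matte Bon's extension theorem for full groups \cite{MB}, where an action either has a point at which the germ map is injective or comes from a symmetric power of the groupoid. From these works we borrow the device of displacing small open sets by finitely many group elements. The quadratic identity of Theorem \ref{theo:C}(3) was used by Haagerup and Olesen \cite{HO}. Recovering spectral projections from elements with small support is a familiar idea, see \cite{Gar,BW24}, and Lemma \ref{lem:mautner} is an argument of Mautner type. Representations on finite configurations go back to Vershik, Gelfand and Graev \cite{VGG}, and our reduction to a transversal follows Mackey's imprimitivity method.

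\section{Preliminaries}\label{sec:prelim}

{\bf Convention.}
Group representations are unitary and representations of C*-algebras are unital. Hilbert spaces need not be separable. A \emph{spectral measure} is a countably additive projection-valued measure of total mass $1$.

\subsection{Weak containment}\label{subsec:weak}
We write $\pi\prec\pi'$ if $\ker\pi'\subset\ker\pi$ in $C^*(G)$, and $\pi\sim\pi'$ if the kernels are equal. We use the following standard criterion. If $\xi$ is a cyclic unit vector of $\pi$, and $g\mapsto\langle\pi(g)\xi,\xi\rangle$ is a pointwise limit of diagonal coefficients of unit vectors of $\pi'$, then $\pi\prec\pi'$.

\subsection{Richard Thompson's groups}
For a word $w$ let $I_w=w\cC$ be the corresponding cylinder. An element $g\in V$ is a homeomorphism of $\cC$ given near each ray $p$ by a prefix replacement $wx\mapsto vx$. We put
\[\ell(g,p)=\log_2g'(p)=|w|-|v|.\]
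The subgroups $F$ and $T$ consist of the elements preserving the lexicographic order and the associated cyclic order. They act on $X$ through binary expansions, and for these groups $I_w$ also denotes the corresponding closed interval. Let $\D\subset X$ be the set of dyadic points if $G=F,T$, and $\D=\varnothing$ if $G=V$. Each $y\in\D$ has an expansion $y^-$ ending in $1^\infty$ and an expansion $y^+$ ending in $0^\infty$. Points of $X\setminus\D$ are identified with rays.

The support $\supp(g)$ is the closure of the set of points moved by $g$, taken in $X$ unless stated otherwise. For a cell $J$ and a closed set $C\subset X$ put
\begin{align*}
\Gamma_J&=\{g\in G:\ \supp(g)\text{ is a compact subset of }J\},\\
G_C^0&=\{g\in G:\ \supp(g)\text{ is a compact subset of }X\setminus C\}.
\end{align*}
For $T$ the whole circle is not a cell. We say that $g,h$ have the \emph{same germ at $C$} if $h^{-1}g\in G_C^0$. We need four facts, which follow from the standard simplicity and transitivity results in \cite{CFP}.

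\begin{itemize}
\item[(G1)] The group $\Gamma_J$ is isomorphic to $[F,F]$ or to $V$, so it is infinite and simple. It contains a copy of $F$, which is finitely generated and not residually finite. By Malcev's theorem, all finite-dimensional representations of $\Gamma_J$ are therefore trivial.

\item[(G2)] Let $G=F,T$. Any two increasing $k$-tuples of dyadic points of a cell $J$ are related by an element of $\Gamma_J$. Any two cyclically ordered $k$-tuples of dyadic points of the circle are related by an element of $T$. Wherever consecutive points bound intervals $I_w$ and $I_v$ in the source and the target, the element can be chosen to be $wx\mapsto vx$.

Let $G=V$. Any two cells are related by a piecewise prefix replacement. Hence any such map between two proper clopen subsets of a cell $J$ extends to an element of $\Gamma_J$.

\item[(G3)] Let $Z_1,\dots,Z_m\subset X$ be pairwise disjoint compact intervals with dyadic endpoints if $G=F,T$, or pairwise disjoint cells not covering $X$ if $G=V$. Let $J_1,\dots,J_m$ be pairwise disjoint cells. By (G2), after renumbering the $Z_i$, some $g\in G$ satisfies $gZ_i\subset J_i$ for all $i$.

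\item[(G4)] The group $G_C^0$ is generated by the $\Gamma_J$ with $J\cap C=\varnothing$. For $V$ this holds because supports are clopen. For $T$ and $C=\varnothing$ it follows from simplicity. In the other cases, write $g$ as the product of its restrictions to the finitely many components of $X\setminus C$ that meet its support.
\end{itemize}

\subsection{Pythagorean representations}
The algebra $\cO$ is generated by isometries $s_0,s_1$ with $s_0s_0^*+s_1s_1^*=1$. It is simple and nuclear \cite{Cuntz}. Hence $\cO^{\ot N}$ is simple, and $N$ representations of $\cO$ with commuting ranges define a representation of $\cO^{\ot N}$. Write $s_w=s_{x_1}\cdots s_{x_k}$ for $w=x_1\cdots x_k$. The element of $V$ given by $w_ix\mapsto v_ix$ on a partition $(I_{w_i})$ is identified with $\sum_is_{v_i}s_{w_i}^*$. A representation of $\cO$ has a spectral measure $\rho$ on $\cC$ determined by $\rho(I_w)=s_ws_w^*$, and $g\rho(Y)g^{-1}=\rho(gY)$ for $g\in V$. The representation is \emph{diffuse} if $\rho$ has no atoms.

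A Pythagorean pair $(A,B)$ on $\fH$ determines a representation of $\cO$ on a space $\scrH\supset\fH$ such that $s_w^*|_\fH=A_w$, and such that the subspaces
\[\fH_k=\Span\{s_w\fH:\ |w|=k\}\]
increase and have dense union. Every representation of $\cO$ arises in this way \cite[Section 7]{BJ}. Its restriction to $G$ is the associated P-representation.

\begin{example}\label{ex:shift}
Let $Z\subset\cC$ be a \emph{tail class}, that is, the set of all rays agreeing with a given one up to finite prefixes. Let $U$ be a unitary on a space $\scrK$. The formula $s_j(\delta_p\ot\xi)=\delta_{jp}\ot U^{-1}\xi$ defines a representation $\kappa_{Z,U}$ of $\cO$ on $\ell^2(Z)\ot\scrK$, in which
\[g(\delta_p\ot\xi)=\delta_{gp}\ot U^{\ell(g,p)}\xi\qquad(g\in V).\]
We write $Z^-$ and $Z^+$ for the tail classes of $1^\infty$ and $0^\infty$.
\end{example}

Taking $U=1$ and using the simplicity of $\cO^{\ot N}$, we find that for any tail classes $Z_1,\dots,Z_N$
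\begin{equation}\label{eq:perm}
\kappa^{\ot N}\sim\ell^2(Z_1\times\dots\times Z_N).
\end{equation}
Repeating a coordinate shows that $\kappa^{\ot N}\prec\kappa^{\ot(N+1)}$ for $N\geq1$. We put $\kappa^{\ot0}=1_G$. If $g_0,\dots,g_N$ have pairwise disjoint supports in $\cC$, then they commute and each basis vector in \eqref{eq:perm} is fixed by one of them. Thus
\begin{equation}\label{eq:vanish}
(1_G\oplus\kappa^{\ot N})\big((g_0-1)\cdots(g_N-1)\big)=0.
\end{equation}

\section{Canonical decomposition of unitary representations}\label{sec:decomp}

In this section $(\pi,\scrH)$ is any representation of $G$. For a cell $J$ let $P_J$ be the projection onto the $\Gamma_J$-fixed vectors, and let $Q_J=1-P_J$. These projections belong to $\pi(\Gamma_J)''$.

\subsection{Decomposition by degree}\label{subsec:degree}

\begin{definition}
Let $\scrH_{\leq n}$ be the joint kernel of the operators $\prod_{i=0}^n(\pi(g_i)-1)$, where $J_0,\dots,J_n$ are pairwise disjoint cells and $g_i\in\Gamma_{J_i}$. With $\scrH_{\leq-1}=\{0\}$, put
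\[\scrH_n=\scrH_{\leq n}\ominus\scrH_{\leq n-1},\qquad\scrH_\infty=\Big(\bigoplus_{n\geq0}\scrH_n\Big)^\perp.\]
\end{definition}

The group $G$ permutes the cells, so these subspaces are invariant. They define the sub-representations $\pi_n$ and $\pi_\infty$. An intertwiner and its adjoint both preserve the spaces $\scrH_{\leq n}$, so intertwiners preserve all the summands. A sub-representation has degree at most $n$ exactly when it lies in $\scrH_{\leq n}$. Hence $\pi_n$ is pure of degree $n$, and every non-zero sub-representation of $\pi_\infty$ has infinite degree. Note that the degree of $\pi$ depends only on $\ker\pi$.

A vector is killed by $\pi(g)-1$ for all $g\in\Gamma_J$ if and only if it is killed by $Q_J$. Operators attached to disjoint cells commute, so we can apply this one factor at a time. For pairwise disjoint cells $J_i$ we obtain
\begin{equation}\label{eq:Q}
\ker\prod_iQ_{J_i}=\bigcap_{g_i\in\Gamma_{J_i}}\ker\prod_i(\pi(g_i)-1).
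\end{equation}

\subsection{Representations of infinite degree}

\begin{theorem}\label{theo:regular}
The following are equivalent:
\begin{enumerate}
\item $\pi$ has infinite degree;
\item $\lambda_G\prec\pi$;
\item $\pi$ is injective on the group ring $\C[G]$.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (2) implies (3). For non-trivial $g_i$ supported in disjoint cells, the terms in the expansion of $\prod_i(g_i-1)$ are distinct group elements. So (3) implies (1).

Assume (1) and fix $g_1,\dots,g_m\in G\setminus\{e\}$. By the criterion of Subsection \ref{subsec:weak}, it suffices to find unit vectors $\xi_k$ with $\langle\pi(g_i)\xi_k,\xi_k\rangle\to0$ for each $i$.

Each $g_i$ moves infinitely many points, so we can choose $x_1,\dots,x_m\in X$ such that the $2m$ points $x_i,g_i^{-1}x_i$ are distinct. Choose cells $J_i\ni x_i$ so small that, with $J_{m+i}=g_i^{-1}J_i$, the cells $J_1,\dots,J_{2m}$ are pairwise disjoint.

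{\bf Claim 1.} There are $h_i\in\Gamma_{J_i}$ such that $z=\prod_{i=1}^m(\pi(h_i)-1)\neq0$.

Since the degree exceeds $m$, there are $h_0,\dots,h_m$ compactly supported in pairwise disjoint cells with $\prod_{i=0}^m(\pi(h_i)-1)\neq0$. Discard $h_0$. The remaining supports lie in sets to which (G3) applies, so the claim follows by conjugating and renumbering.

{\bf Claim 2.} There are self-adjoint operators $a_j$ and real numbers $c_j$, $1\leq j\leq2m$, such that
\[a_{m+i}=\pi(g_i)^*a_i\pi(g_i)\quad\text{and}\quad c_i\neq c_{m+i}\qquad(1\leq i\leq m),\]
and such that $d=\sum_j(a_j-c_j)^2$ is not invertible.

Let $\cB\subset B(\scrH)$ be the C*-algebra generated by the groups $\pi(\Gamma_{J_j})$, $1\leq j\leq 2m$. Choose an irreducible representation $\psi$ of $\cB$ with $\psi(z)\neq0$. The von Neumann algebras $M_j=\psi(\pi(\Gamma_{J_j}))''$ commute with one another. The centre of each commutes with $\psi(\cB)$, so each is a factor. It follows by induction that $q_1\cdots q_{2m}\neq0$ for all non-zero projections $q_j\in M_j$. Indeed, if $r=q_1\cdots q_{j-1}\neq0$, then $x\mapsto xr$ is a non-zero normal $*$-homomorphism on the factor $M_j$, hence injective.

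For $i\leq m$ we have $\psi(\pi(h_i))\neq1$. Since $\Gamma_{J_i}$ is perfect, it does not act by scalars. So there is a self-adjoint $a_i\in\Span\pi(\Gamma_{J_i})$ such that the spectrum of $\psi(a_i)$ has at least two points. The operator $a_{m+i}=\pi(g_i)^*a_i\pi(g_i)$ lies in $\Span\pi(\Gamma_{J_{m+i}})$. Choose any $c_{m+i}$ in the spectrum of $\psi(a_{m+i})$, and then $c_i\neq c_{m+i}$ in the spectrum of $\psi(a_i)$.

For $\ep>0$ let $q_j$ be the spectral projection of $\psi(a_j)$ for $(c_j-\ep,c_j+\ep)$. On the non-zero range of $q_1\cdots q_{2m}$ the operator $\psi(d)$ has norm at most $2m\ep^2$. Thus $\psi(d)$ is not invertible. So $d$ is not invertible in $\cB$, nor therefore in $B(\scrH)$. This proves the claim.

Since $d\geq0$, there are unit vectors $\xi_k\in\scrH$ with $\langle d\xi_k,\xi_k\rangle\to0$. This means that $(a_j-c_j)\xi_k\to0$ for all $j$. From $\pi(g_i)a_{m+i}=a_i\pi(g_i)$ we get
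\begin{align*}
(c_i-c_{m+i})\langle\pi(g_i)\xi_k,\xi_k\rangle
={}&\langle\pi(g_i)(a_{m+i}-c_{m+i})\xi_k,\xi_k\rangle\\
&-\langle\pi(g_i)\xi_k,(a_i-c_i)\xi_k\rangle.
\end{align*}
The right-hand side tends to zero and $c_i\neq c_{m+i}$, which proves (2).
\end{proof}

Together with Subsection \ref{subsec:degree}, this proves Theorem \ref{theo:A}(1).

\subsection{The support measure}

\begin{lemma}\label{lem:mautner}
If $J,K$ are cells with $J\cap K\neq\varnothing$ and $L=J\cup K$ is a cell, then $P_KP_J=P_JP_K=P_L$.
\end{lemma}

\begin{proof}
This is clear if one cell contains the other, so assume otherwise. By taking adjoints it suffices to treat one of the two products. Let $\xi$ be fixed by $\Gamma_J$. We will find convex combinations $\xi_N$ of vectors in $\pi(\Gamma_K)\xi$ such that
\begin{equation}\label{eq:almost}
\|\pi(h)\xi_N-\xi_N\|\to0\quad\text{for all }h\in\Gamma_L.
\end{equation}
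A weak cluster point $\zeta$ of $(\xi_N)$ is then fixed by $\Gamma_L$, and satisfies $P_K\zeta=P_K\xi$ and $P_L\zeta=P_L\xi$. So $P_K\xi=\zeta=P_L\xi$, and $P_KP_J=P_LP_J=P_L$ follows.

Suppose $G=F,T$. Exchanging $J$ and $K$ if necessary, write $J=(a,c)$ and $K=(b,d)$ with $a<b<c<d$. Choose $g_N\in\Gamma_K$ with $g_N(c)\to d$. The vector $\xi_N=\pi(g_N)\xi$ is fixed by $\Gamma_{(a,g_N(c))}$. Each $h\in\Gamma_L$ lies in this group for large $N$, which gives \eqref{eq:almost}.

Suppose $G=V$ and let $Z=L\setminus J$, a non-empty proper clopen subset of $K$. For $g\in\Gamma_L$ the vector $\pi(g)\xi$ depends only on $g|_Z$. Call a pair $(g,g')$ of elements of $\Gamma_L$ \emph{separated} if $gZ$ and $g'Z$ are disjoint and do not cover $L$. If $(g,g')$ and $(f,f')$ are separated, then by (G2) some $t\in\Gamma_L$ satisfies $tg=f$ and $tg'=f'$ on $Z$. Hence $\langle\pi(g)\xi,\pi(g')\xi\rangle$ has the same value $c$ for all separated pairs.

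Choose pairwise disjoint cylinders $Z_1,Z_2,\dots$ in $K$ and elements $g_k\in\Gamma_K$ with $g_kZ=Z_k$. Put $\xi_N=\frac1N\sum_{k\leq N}\pi(g_k)\xi$ and fix $h\in\Gamma_L$. For all but finitely many $k$ the set $hZ_k$ is a cylinder. For such $k$, the pair $(hg_k,g_l)$ is separated unless $hZ_k\subset Z_l$, or $Z_l\subset hZ_k$, or $Z_l=L\setminus hZ_k$. In each of these cases one of the two indices determines the other. So only $O(N)$ of the pairs $(hg_k,g_l)$ with $k,l\leq N$ fail to be separated, and $\langle\pi(h)\xi_N,\xi_N\rangle\to c$. This holds for every $h$, including $h=e$, and \eqref{eq:almost} follows.
\end{proof}

\begin{lemma}\label{lem:cover}
The projections $P_J$ commute with one another. Assume that $G\neq V$ or that $\pi$ has finite degree. If a cell $J$ is covered by cells $K_1,\dots,K_m$, then $P_{K_1}\cdots P_{K_m}\leq P_J$.
\end{lemma}

\begin{proof}
Projections of disjoint cells commute. For $F$ and $V$, Lemma \ref{lem:mautner} handles all other pairs. For $T$ it handles all other pairs of cells of length less than $1/2$, and it also expresses every $P_J$ as a product of projections of such short cells. This proves the first assertion.

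Let $\xi$ be fixed by all the $\Gamma_{K_i}$. If $G=F,T$, the components of the sets $K_i\cap J$ are finitely many cells covering the connected set $J$. List them so that each one after the first meets the union of the preceding ones. Repeated use of Lemma \ref{lem:mautner} gives $P_J\xi=\xi$.

Let $G=V$ and let $\pi$ have degree at most $n$. By Lemma \ref{lem:mautner} and induction on $m$, it suffices to show that $P_KP_{K'}=P_{K\cup K'}$ for disjoint cells $K,K'$. Choose pairwise disjoint cells $L_0,\dots,L_n\subset K\cup K'$, each meeting both $K$ and $K'$. Two applications of Lemma \ref{lem:mautner} give $P_KP_{L_i}P_{K'}=P_{K\cup K'}$. So $r=P_KP_{K'}-P_{K\cup K'}$ satisfies $rP_{L_i}=0$ for all $i$. Thus $r=rQ_{L_0}\cdots Q_{L_n}$, which is zero by \eqref{eq:Q}.
\end{proof}

Let $\Omega$ be the set of closed subsets of $X$. Its usual Borel structure is generated by the countably many sets
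\[\Omega(J)=\{C\in\Omega:\ C\cap J=\varnothing\},\qquad J\text{ a cell},\]
which separate points. Let $\Omega_n\subset\Omega$ consist of the sets with exactly $n$ elements. A spectral measure $E$ on $\Omega$, acting on $\scrH$, is \emph{covariant} if $\pi(g)E(Y)\pi(g)^*=E(gY)$ for all $g$ and $Y$. It is \emph{local} if $\pi(g)E(Y)=E(Y)$ whenever $g\in G_C^0$ for all $C\in Y$. In that case $\pi(g)E(Y)=\pi(h)E(Y)$ whenever $g$ and $h$ have the same germ at every $C\in Y$.

\begin{theorem}\label{theo:support}
Assume that $G\neq V$ or that $\pi$ has finite degree. There is a unique spectral measure $E$ on $\Omega$ such that $E(\Omega(J))=P_J$ for every cell $J$. It is covariant and local, and $\scrH_n=E(\Omega_n)\scrH$. An intertwiner between two such representations also intertwines their measures.
\end{theorem}

We call $E$ the \emph{support measure} of $\pi$.

\begin{proof}
The countably many commuting projections $P_J$ have a joint spectral measure on the space of functions $\omega$ from cells to $\{0,1\}$, with $P_J$ corresponding to $\{\omega(J)=1\}$. Almost every $\omega$ satisfies the following countably many conditions.
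\begin{itemize}
\item If $J\subset K_1\cup\dots\cup K_m$ and $\omega(K_i)=1$ for all $i$, then $\omega(J)=1$.
\item If $\omega(J')=1$ for every cell $J'$ with compact closure in $J$, then $\omega(J)=1$.
\end{itemize}
The first is Lemma \ref{lem:cover}. The second holds because $\Gamma_J$ is the union of these $\Gamma_{J'}$. For such $\omega$ put $C(\omega)=X\setminus\bigcup_{\omega(J)=1}J$. By compactness and the two conditions, $C(\omega)\cap J=\varnothing$ if and only if $\omega(J)=1$. So $\omega\mapsto C(\omega)$ is Borel, and the push-forward $E$ of the joint spectral measure has the required property.

Finite intersections of the sets $\Omega(J)$ determine a measure. This gives uniqueness, and also the assertion on intertwiners, since these intertwine the $P_J$. Covariance follows from uniqueness and $\pi(g)P_J\pi(g)^*=P_{gJ}$.

By (G4), the set $\{C:g\in G_C^0\}$ is a countable union of sets $\Omega(J_1)\cap\dots\cap\Omega(J_k)$ with $g\in\Gamma_{J_1}\cdots\Gamma_{J_k}$. The operator $\pi(g)$ is the identity on the range of each $P_{J_1}\cdots P_{J_k}$, so $E$ is local. Finally, $|C|>n$ if and only if $C$ meets $n+1$ pairwise disjoint cells. By \eqref{eq:Q}, $\scrH_{\leq n}$ is therefore the range of $E(\{C:|C|\leq n\})$.
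\end{proof}

\begin{lemma}\label{lem:local}
Suppose that $\pi$ admits a covariant local spectral measure $E$ concentrated on $\Omega_n$. Then $\pi$ is pure of degree $n$ and $E$ is its support measure.
\end{lemma}

\begin{proof}
Locality gives $E(\Omega(J))\leq P_J$. Conversely, let $\xi$ be fixed by $\Gamma_J$ and put $\mu=\langle E(\cdot)\xi,\xi\rangle$. Then $\nu(Y)=\int|C\cap Y|\,d\mu(C)$ is a finite $\Gamma_J$-invariant measure on $X$. By (G2), every point of $J$ has a neighbourhood with infinitely many disjoint $\Gamma_J$-translates. So $\nu(J)=0$, that is, $\xi=E(\Omega(J))\xi$. Hence $P_J=E(\Omega(J))$. By \eqref{eq:Q} the degree of $\pi$ is at most $n$, and Theorem \ref{theo:support} applies.
\end{proof}

\subsection{Diffuse and atomic parts}

\begin{proof}[Proof of Theorem \ref{theo:B}(1)]
Let $G=F$. Let $\pi_a$ be the restriction of $\pi$ to $\bigoplus_CE(\{C\})\scrH$, and $\pi_d$ its restriction to the orthogonal complement. The group $F$ permutes the summands. Hence $\pi_a\cong\bigoplus_C\Ind_{F_C}^F\theta_C$, summed over orbit representatives, where $\theta_C$ is the action of $F_C$ on $E(\{C\})\scrH$. By locality $\theta_C$ is trivial on $F_C^0$.

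Consider $\Ind_H^F\theta$ with $0<\dim\theta<\infty$, and a unit vector $\xi$ in the fibre over the coset $H$. If $\Gamma_J\subset H$, then $P_J\xi=\xi$ by (G1). Otherwise $\Gamma_J\cap H$ has infinite index in the infinite simple group $\Gamma_J$. Then $\xi$ has infinitely many orthogonal $\Gamma_J$-translates, so $P_J\xi=0$. The scalar spectral measure of $\xi$ thus takes only the values $0$ and $1$ on a countable separating family, so it is a Dirac mass. The support measure of $\pi_d$ has no atoms, and therefore $\Ind_H^F\theta\not\subset\pi_d$.

If $\lambda_F\not\prec\pi$, then $\pi$ has finite degree by Theorem \ref{theo:regular}, so only finite sets $C$ occur. For such $C$, the one-sided slopes at the points of $C\cup\{0,1\}$ embed $F_C/F_C^0$ in $\Z^{2|C|+2}$. If $\scrH$ is separable, then only countably many orbits occur, and each $\theta_C$ is a direct integral of characters $\chi$ of $F_C/F_C^0$. Induction commutes with direct integrals \cite[Theorem 10.1]{Mackey}. It remains to see that $\Ind_{F_C}^F\chi$ is irreducible. By Lemma \ref{lem:local}, its support measure is the evident one on the orbit of $C$. So its commutant preserves the line $\C\delta_C$, which is cyclic, and thus consists of scalars.
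\end{proof}

\section{Classification of representations of finite degree}\label{sec:finite}

Fix $n\geq0$. Let $\Sigma$ be the trivial, cyclic or full permutation group of $\{1,\dots,n\}$ according as $G=F,T$ or $V$. Let $X^{(n)}\subset X^n$ be the set of tuples of distinct points, required to be increasing for $F$ and cyclically ordered for $T$. The actions of $G$ and $\Sigma$ on $X^{(n)}$ commute, and $X^{(n)}/\Sigma=\Omega_n$.

We name the generators of $\cA_n(G)$ as follows. For $1\leq i\leq n$, the $i$th copy of $\cO$ is generated by $s_{i,0},s_{i,1}$, and $g_{(i)}$ is the image of $g\in G$ in it. The $i$th copy of $C^*(\Z^2)$ has unit $e_i$ and generators $u_{i,-},u_{i,+}$. For $V$ we set $e_i=0$. For $F$, the extra factor $C^*(\Z^2)$ is generated by $u_{0,-},u_{0,+}$. For $a\in\Sigma$, the unitary $t_a$ conjugates the $i$th factor onto the $a(i)$th.

\subsection{A family of models}

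\begin{construction}\label{con:model}
Let $\theta$ be an admissible representation of $\cA_n(G)$ on $\scrK$. For $S\subset\{1,\dots,n\}$ let $\scrK_S$ be the range of $\prod_{i\in S}e_i\prod_{i\notin S}(1-e_i)$. Put $\widehat S=S\cup\{0\}$ if $G=F$ and $\widehat S=S$ otherwise, and set $y_0^-=1^\infty$ and $y_0^+=0^\infty$. On
\[\ti\scrK=\bigoplus_S\ell^2(\D^S)\ot\scrK_S\]
define a representation of $G$ by
\begin{equation}\label{eq:model}
\ti\pi(g)(\delta_y\ot\xi)=\delta_{gy}\ot\prod_{i\in\widehat S}u_{i,-}^{\ell(g,y_i^-)}u_{i,+}^{\ell(g,y_i^+)}\prod_{i\notin S}g_{(i)}\,\xi,
\end{equation}
for $y=(y_i)_{i\in S}\in\D^S$ and $\xi\in\scrK_S$. Here and below, $i\notin S$ means $i\in\{1,\dots,n\}\setminus S$.

The summand indexed by $S$ carries $n$ commuting spectral measures on $X$. For $i\in S$ take the one given by the coordinate $y_i$. For $i\notin S$ take the measure $\rho$ of the $i$th copy of $\cO$. If $G\neq V$, admissibility says that the latter vanishes on eventually constant rays, so it is a measure on $X\setminus\D$. Their joint spectral measures, summed over $S$, give a $G$-covariant spectral measure $\ti E$ on $X^n$.

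The group $\Sigma$ acts by $\ti t_a(\delta_y\ot\xi)=\delta_{y\circ a^{-1}}\ot t_a\xi$. This action commutes with $\ti\pi$ and permutes the coordinates of $\ti E$. We define $(\pi_\theta,\scrH_\theta)$ to be the restriction of $\ti\pi$ to the $\Sigma$-invariant vectors of $\ti E(X^{(n)})\ti\scrK$.
\end{construction}

Pushing $\ti E$ forward along $X^{(n)}\to\Omega_n$ gives a covariant spectral measure on $\scrH_\theta$. It is local by \eqref{eq:model}, because $gs_w=s_w$ when $g$ is trivial on $I_w$. By Lemma \ref{lem:local}, $\pi_\theta$ is pure of degree $n$ and this is its support measure.

\subsection{Reduction to a transversal}\label{subsec:transversal}

Fix words $w_1<\dots<w_n$ of equal length and pairwise disjoint cells $J_i\supsetneq I_{w_i}$. If $G=F,T$, we take the $J_i$ with closures in $(0,1)$, we let $m_i$ be the midpoint of $I_{w_i}$, and we put $W_i=(I_{w_i}\setminus\D)\cup\{m_i\}$. If $G=V$, we put $W_i=I_{w_i}$. Define subsets $W\subset W'$ of $\Omega_n$ by
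\[W=\{\{x_1,\dots,x_n\}:\ x_i\in W_i\},\qquad W'=\{\{x_1,\dots,x_n\}:\ x_i\in J_i\}.\]

Every $G$-orbit in $\Omega_n$ meets $W$. For $V$ this follows from (G3). For $F$ and $T$, use (G2) to send the dyadic points of a given set to the appropriate midpoints, and small intervals around its other points onto the appropriate $I_{w_i}$.

By (G2) we can choose the following elements of $G$.
\begin{itemize}
\item For $\ep=0,1$, an element $f_{i,\ep}\in\Gamma_{J_i}$ with $f_{i,\ep}(w_ix)=w_i\ep x$. For a word $\alpha=\ep_1\cdots\ep_k$ put $f_{i,\alpha}=f_{i,\ep_1}\cdots f_{i,\ep_k}$, so that $f_{i,\alpha}(w_ix)=w_i\alpha x$.
\item If $G=F,T$, elements $f_{i,\pm}\in\Gamma_{J_i}$ fixing $m_i$, with $\ell(f_{i,\pm},m_i^\pm)=1$. We take $f_{i,-}$ trivial to the right of $m_i$ and $f_{i,+}$ trivial to its left.
\item If $G=F$, elements $f_{0,-}$ and $f_{0,+}$ with $\ell(f_{0,\pm},y_0^\pm)=1$, supported in disjoint neighbourhoods of $1$ and $0$ that avoid all the $J_i$.
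\item For $a\in\Sigma$, an element $f_a$ with $f_a(w_ix)=w_{a(i)}x$ for all $i$. We take $f_a=e$ when $a$ is the identity.
\end{itemize}

\begin{construction}\label{con:R}
Let $(\pi,\scrH)$ be pure of degree $n$, with support measure $E$. On $\scrK=E(W)\scrH$ put $e_i=E(\{C\in W:x_i=m_i\})$, or $e_i=0$ if $G=V$. Define operators on $\scrK$ by
\[s_{i,\ep}=\pi(f_{i,\ep})(1-e_i),\quad u_{i,\pm}=\pi(f_{i,\pm})e_i,\quad u_{0,\pm}=\pi(f_{0,\pm}),\quad t_a=\pi(f_a),\]
omitting those that do not occur for $G$. They preserve $\scrK$ by covariance.
\end{construction}

\begin{lemma}
These operators define an admissible representation $R(\pi)$ of $\cA_n(G)$.
\end{lemma}

\begin{proof}
The elements $f_{i,0}$ and $f_{i,1}$ map $\{C\in W:x_i\notin\D\}$ onto two sets that partition it. This gives the Cuntz relations on $(1-e_i)\scrK$, and
\begin{equation}\label{eq:diag}
s_{i,\alpha}s_{i,\alpha}^*=E(\{C\in W:\ x_i\in I_{w_i\alpha}\setminus\D\}).
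\end{equation}
If $G\neq V$ and $\alpha=\ep^k$, these sets decrease to the empty set as $k\to\infty$, which gives admissibility. The elements $f_{i,-}$ and $f_{i,+}$ commute and preserve $\{C\in W:x_i=m_i\}$, so $u_{i,\pm}$ are commuting unitaries of $e_i\scrK$.

On $E(W')\scrH$, let $M_i$ be the von Neumann algebra generated by $\pi(\Gamma_{J_i})$ and the spectral projections of the coordinate $x_i$. The $M_i$ commute with one another, and with the two commuting unitaries $\pi(f_{0,\pm})$. We have $E(W)=r_1\cdots r_n$, where $r_i\in M_i$ is the projection for $x_i\in W_i$. The generators with index $i$ are restrictions of elements of $r_iM_ir_i$. So generators with different indices generate commuting C*-algebras.

Finally, $f_af_b$ and $f_{ab}$ have the same germ at each $C\in W$, and so do $f_af_{i,\ep}$ and $f_{a(i),\ep}f_a$. The elements $f_af_{i,\pm}$ and $f_{a(i),\pm}f_a$ have the same germ at each $C\in W$ with $x_i=m_i$. Locality and covariance now give the relations involving the $t_a$.
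\end{proof}

By Theorem \ref{theo:support}, an intertwiner from $\pi$ to $\pi'$ restricts to an intertwiner from $R(\pi)$ to $R(\pi')$. So $R$ is a functor, compatible with adjoints and direct sums. The next result is Theorem \ref{theo:A}(2).

\begin{theorem}\label{theo:equivalence}
The functor $R$ is an equivalence from the category of representations of $G$ that are pure of degree $n$ to the category of admissible representations of $\cA_n(G)$. Moreover, $R(\pi_\theta)\cong\theta$ and $\pi\cong\pi_{R(\pi)}$.
\end{theorem}

\begin{proof}
Let $\pi,E,\scrK$ be as in Construction \ref{con:R}, and let $M\subset B(\scrK)$ be the von Neumann algebra generated by $R(\pi)$.

{\bf Claim 1.} For every $g\in G$, the compression $E(W)\pi(g)|_\scrK$ belongs to $M$.

The sets defining the $e_i$ and the sets in \eqref{eq:diag} generate the Borel structure of $W$. So $E(Y)\in M$ for every Borel set $Y\subset W$.

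Let $C=\{x_1,\dots,x_n\}\in W\cap g^{-1}W$. Then $gx_i\in W_{a(i)}$ for a permutation $a$, and $a\in\Sigma$ because $F$ and $T$ preserve the order and the cyclic order. Let $S=\{i:x_i\in\D\}$. For $i\in S$, the element $f_a^{-1}g$ fixes $x_i=m_i$. For $i\notin S$, it is given near $x_i$ by a replacement $w_i\beta_ix\mapsto w_i\alpha_ix$, where $x_i\in I_{w_i\beta_i}$. Hence, for suitable integers $k_i,l_i$, the element $g$ has the same germ at $C$ as
\[f_a\prod_{i\in\widehat S}f_{i,-}^{k_i}f_{i,+}^{l_i}\prod_{i\notin S}f_{i,\alpha_i}f_{i,\beta_i}^{-1}.\]
There are countably many possible data $(a,S,k_i,l_i,\alpha_i,\beta_i)$. So $W\cap g^{-1}W$ is a countable disjoint union of Borel sets $Y$, on each of which one choice of data works. By locality,
\[\pi(g)E(Y)=t_a\prod_{i\in\widehat S}u_{i,-}^{k_i}u_{i,+}^{l_i}\prod_{i\notin S}s_{i,\alpha_i}s_{i,\beta_i}^*\,E(Y)\in M.\]
The compression of $\pi(g)$ is the strong sum of these operators, and the claim follows.

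{\bf Claim 2.} The functor $R$ is fully faithful.

The translates of $W$ cover $\Omega_n$, so $\pi(G)\scrK$ spans a dense subspace of $\scrH$. Hence $R$ is faithful. Let $u$ be a unitary in $M'$. By Claim 1, $\langle\pi(g)u\xi,u\eta\rangle=\langle\pi(g)\xi,\eta\rangle$ for all $\xi,\eta\in\scrK$ and $g\in G$. So $\pi(g)\xi\mapsto\pi(g)u\xi$ extends to an operator in $\pi(G)'$. Unitaries span $M'$, so every element of $M'$ extends to an element of $\pi(G)'$. Applying this to $\pi\oplus\pi'$ and taking a corner shows that $R$ is full.

{\bf Claim 3.} For every admissible $(\theta,\scrK)$ we have $R(\pi_\theta)\cong\theta$.

For $\xi\in\scrK_S$ put $\iota\xi=\delta_{(m_i)_{i\in S}}\ot\prod_{i\notin S}s_{i,w_i}\xi$. This defines a unitary from $\scrK$ onto $\ti E(W_1\times\dots\times W_n)\ti\scrK$. The $\Sigma$-translates of $W_1\times\dots\times W_n$ are disjoint and form the preimage of $W$ in $X^{(n)}$. So
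\[j=|\Sigma|^{-1/2}\sum_{a\in\Sigma}\ti t_a\iota\]
is a unitary from $\scrK$ onto $E(W)\scrH_\theta$, and it intertwines the projections $e_i$.

In $\cO$ we have $f_{i,\ep}s_{w_i}=s_{w_i}s_\ep$ and $f_as_{w_i}=s_{w_{a(i)}}$. Also $f_a$ has slope one on each $I_{w_i}$, because the $w_i$ have equal length. Formula \eqref{eq:model} therefore gives
\begin{align*}
\ti\pi(f_{i,\ep})\iota(1-e_i)&=\iota s_{i,\ep},&\ti\pi(f_{i,\pm})\iota e_i&=\iota u_{i,\pm},\\
\ti\pi(f_{0,\pm})\iota&=\iota u_{0,\pm},&\ti t_a\ti\pi(f_a)\iota&=\iota t_a.
\end{align*}
Since $\ti\pi$ commutes with $\Sigma$, summing over $\Sigma$ shows that $j$ intertwines all the generators. This proves the claim.

Thus $R$ is an equivalence. By Claim 2, the unitary equivalence $R(\pi_{R(\pi)})\cong R(\pi)$ lifts to a unitary equivalence $\pi_{R(\pi)}\cong\pi$.
\end{proof}

\begin{example}
Let $\sigma_1,\dots,\sigma_n$ be irreducible diffuse representations of $\cO$. The joint spectral measure of their tensor product vanishes on the diagonals of $X^n$. Cutting according to the order of the coordinates writes the representation $\sigma_1\ot\dots\ot\sigma_n$ of $F$ as a sum of $n!$ models $\pi_\theta$. Each $\theta$ is given by an irreducible representation $\sigma_{a(1)}\ot\dots\ot\sigma_{a(n)}$ of $\cO^{\ot n}$, with $u_{0,\pm}=1$. So the tensor product is a sum of exactly $n!$ irreducible representations of $F$.
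\end{example}

\subsection{Comparison with tensor powers}

\begin{proof}[Proof of Theorem \ref{theo:A}(3)]
If $\pi$ has infinite degree, then $\lambda_G\prec\pi$ by Theorem \ref{theo:regular}. If $\pi\prec1_G\oplus\kappa^{\ot N}$, then $\pi$ has degree at most $N$ by \eqref{eq:vanish}, so $\lambda_G\not\prec\pi$. It remains to prove the weak containment in finite degree and its optimality.

Consider the summand of \eqref{eq:model} indexed by $S$. The map
\[\delta_y\ot\xi\mapsto\bigotimes_{i\in\widehat S}(\delta_{y_i^-}\ot\delta_{y_i^+})\ot\xi\]
embeds it in $(\ell^2(Z^-)\ot\ell^2(Z^+))^{\ot\widehat S}\ot\scrK_S$. This space carries $k=2|\widehat S|+n-|S|$ commuting representations of $\cO$: the representations $\kappa_{Z^\pm,u_{i,\pm}}$ for $i\in\widehat S$, each on its own copy of $\ell^2(Z^\pm)$, and the given ones for $i\notin S$. They define a representation of $\cO^{\ot k}$. By Example \ref{ex:shift}, the embedding intertwines $\ti\pi(g)$ with $g^{\ot k}$. So this summand is weakly contained in $\kappa^{\ot k}$.

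Here $k\leq2n+2$ for $F$, $k\leq2n$ for $T$, and $k=n$ for $V$. If $\pi$ has degree $n$, then each of $\pi_0,\dots,\pi_n$ is a model by Theorem \ref{theo:equivalence}. Since $\kappa^{\ot k}\prec1_G\oplus\kappa^{\ot N}$ for $k\leq N$, the stated containment follows.

For $V$, optimality follows from \eqref{eq:vanish}. For $F$ and $T$, let $\theta$ be the character of $\cA_n(G)$ with $e_i=t_a=1$ and with every $u_{i,\pm}$ equal to $-1$. The product of all the operators $\pi_\theta(f_{i,\pm})-1$ is a non-zero scalar on $E(W)\scrH_\theta$. There are $2n+2$ elements $f_{i,\pm}$ for $F$ and $2n$ for $T$, and they have pairwise disjoint supports in $\cC$. By \eqref{eq:vanish}, no smaller $N$ is possible.
\end{proof}

\begin{proposition}\label{prop:V}
If $\pi$ is a non-zero representation of $V$ that is pure of degree $n\geq1$, then $\pi\sim\kappa^{\ot n}$.
\end{proposition}

\begin{proof}
The preceding proof gives $\pi\prec\kappa^{\ot n}$. For the converse, choose distinct tail classes $Z_1,\dots,Z_n$ of aperiodic rays. Let $z\in Z_1\times\dots\times Z_n$, and let $C\in\Omega_n$ be its set of coordinates. If $gC=C$, then $g$ fixes each coordinate because the classes are distinct, and it is trivial near each coordinate by aperiodicity.

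Let $Y_k\subset\Omega_n$ consist of the sets with one point in each of the $n$ cylinders of length $k$ that meet $C$, where $k$ is large enough for these to be distinct. By (G3), the countably many translates of $Y_k$ cover $\Omega_n$. So $E(Y_k)\neq0$, and we can choose a unit vector $\xi_k$ in its range.

Fix $g\in V$ and let $k$ be large. If $gz=z$, then $\pi(g)\xi_k=\xi_k$ by locality. Otherwise $gC\neq C$, so $gY_k\cap Y_k=\varnothing$ and $\pi(g)\xi_k\perp\xi_k$. The coefficients of the $\xi_k$ therefore converge to that of $\delta_z$. This holds for every $z$, so $\ell^2(Z_1\times\dots\times Z_n)\prec\pi$, and we conclude by \eqref{eq:perm}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:D}]
Let $\pi\neq0$ with $\lambda_V\not\prec\pi$, so that $\pi$ has finite degree $n$. The summand $\pi_0$ is a multiple of $1_V$, which settles the case $n=0$. If $n\geq1$, then $\pi_n\neq0$, and Proposition \ref{prop:V} gives $\pi_k\prec\kappa^{\ot k}\prec\kappa^{\ot n}\prec\pi_n$ for $1\leq k\leq n$. So $\pi$ is weakly equivalent to $\kappa^{\ot n}$ or to $1_V\oplus\kappa^{\ot n}$.

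By Proposition \ref{prop:V}, $\kappa^{\ot n}$ has degree $n$. Moreover $1_V\not\prec\kappa^{\ot n}$, since almost invariant vectors in \eqref{eq:perm} would yield a $V$-invariant probability measure on $\cC$. Hence the listed classes are distinct.

We have shown that every non-zero representation weakly contains $1_V$, $\kappa$ or $\lambda_V$. So every proper closed ideal of $C^*(V)$ lies in one of the three corresponding kernels. These kernels are distinct, since the degrees are $0$, $1$ and $\infty$. They are maximal, because $V$ generates the simple algebra $\cO$ \cite{HO} and $C_r^*(V)$ is simple \cite{LBMB18}.
\end{proof}

\subsection{Irreducible representations of $F$}

Let $\pi$ be an irreducible representation of $F$ with $\lambda_F\not\prec\pi$. It is pure of some finite degree $n$, so $\pi\cong\pi_\theta$ with $(\theta,\scrK)$ irreducible. The central elements $e_i$ and $u_{i,\pm}$ act by scalars, and $\scrK=\scrK_S$ for a single $S$. Put
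\[S^*=\{i\in S:\ u_{i,-}\neq1\text{ and }u_{i,+}\neq1\}.\]
The \emph{label} of $\pi$ is $((u_{0,-},u_{0,+}),b_1,\dots,b_n)\in(\bS)^2\times\Lambda^n$, where $b_i=(u_{i,-},u_{i,+})$ if $i\in S^*$ and $b_i=*$ otherwise.

\begin{proof}[Proof of Theorem \ref{theo:B}(2)]
Every label is realised by a character $\theta$ with $S=\{1,\dots,n\}$. Then $\pi_\theta$ acts on the $\ell^2$-space of increasing $n$-tuples of dyadic points, which form a single orbit. So it is a monomial representation $\Ind_{F_C}^F\chi$ with $C\subset\D$. It remains to prove two claims.

{\bf Claim 1.} The label determines $\ker\pi$.

Let $i\in S\setminus S^*$. One of $u_{i,\pm}$ equals $1$. So the action of $F$ on the $i$th factor $\ell^2(\D)$ in \eqref{eq:model} is that of Example \ref{ex:shift} on $\ell^2(Z^-)$ or $\ell^2(Z^+)$, with the constant ray removed. Tensoring $\scrK$ with these spaces $\ell^2(Z^\pm)$ gives a non-zero space $\scrK'$ carrying a representation of $\cO^{\ot k}$, whose $k=n-|S^*|$ factors are indexed by the $i\notin S^*$.

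In this way $\pi$ becomes a sub-representation of $g\mapsto\nu(g)\ot g^{\ot k}$ on $\ell^2(\D^{S^*})\ot\scrK'$. The representation $\nu$ collects the factors of \eqref{eq:model} indexed by $S^*\cup\{0\}$, and depends only on the label. Put $s=\bigotimes_{i\notin S^*}s_{w_i}$ and $m=(m_i)_{i\in S^*}$. The space of $\pi$ contains $\delta_m\ot s\scrK'$, because the intervals $I_{w_i}$ are disjoint, increasing and contained in $(0,1)$. The formula
\[\Phi(g)=\langle\nu(g)\delta_m,\delta_m\rangle\,s^*g^{\ot k}s\]
defines a completely positive map $\Phi:C^*(F)\to\cO^{\ot k}$ depending only on the label. The compression of $\pi(x)$ to $\delta_m\ot s\scrK'$ is the image of $\Phi(x)$ in $B(\scrK')$. This subspace is cyclic since $\pi$ is irreducible, and $\cO^{\ot k}$ acts faithfully on $\scrK'$ since it is simple. Hence $\pi(x)=0$ if and only if $\Phi(gxh)=0$ for all $g,h\in F$.

{\bf Claim 2.} The kernel of $\pi$ determines the label.

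It determines the degree $n$. Let $\scrL=E(W')\scrH$, which is the range of $Q_{J_1}\cdots Q_{J_n}$. By \eqref{eq:Q}, $\scrL$ is the closed span of the ranges of the operators $\prod_i(\pi(h_i)-1)$ with $h_i\in\Gamma_{J_i}$. So the set of $x\in\C[F]$ with $\pi(x)\scrL=0$ depends only on $\ker\pi$.

By \eqref{eq:model}, $f_{0,\pm}$ acts on $\scrL$ as the scalar $u_{0,\pm}$, so these two scalars are determined. For $i\geq1$ put $z_i=(f_{i,-}-1)(f_{i,+}-1)$. At a set $C\in W'$ with $x_i\neq m_i$, one of the commuting elements $f_{i,\pm}$ has trivial germ. So $\pi(z_i)$ vanishes on the corresponding part of $\scrL$. The part where $x_i=m_i$ is non-zero exactly when $i\in S$, and $f_{i,\pm}$ acts on it as $u_{i,\pm}$. Hence $\pi(z_i)\scrL\neq0$ if and only if $i\in S^*$. In that case $u_{i,\pm}$ is the unique scalar $c$ with $\pi((f_{i,\pm}-c)z_i)\scrL=0$.
\end{proof}

\section{Classification of Pythagorean representations}\label{sec:pyth}

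Let $(A,B)$ be a Pythagorean pair on $\fH$. Let $\scrH$ be the associated representation space of $\cO$, with spectral measure $\rho$, and let $\sigma$ be the restriction to $F$. For a ray $p$ put $\scrH(p)=\rho(\{p\})\scrH$. The isometry $s_w$ maps $\scrH(p)$ onto $\scrH(wp)$.

\subsection{Atoms and unitary asymptotes}

The \emph{unitary asymptote} of a contraction $D$ on $\fH$ is a unitary $U$ on a space $\scrK$, together with an operator $Y:\fH\to\scrK$, such that
\[YD=UY,\qquad\|Y\xi\|=\lim_k\|D^k\xi\|,\qquad\overline{\textstyle\bigcup_{k\geq0}U^{-k}Y\fH}=\scrK.\]
These conditions determine $U$ up to unitary equivalence, see \cite[Chapter IX]{NFBK}.

\begin{lemma}\label{lem:atoms}
For every ray $p$ we have $\dim\scrH(p)=m(p)$. For every non-empty word $w$, the restriction of $s_w^*$ to $\scrH(w^\infty)$ is the unitary asymptote $U_w$ of $A_w$.
\end{lemma}

\begin{proof}
Let $Y_p:\fH\to\scrH(p)$ be the restriction of $\rho(\{p\})$. Since $\rho(\{p\})$ is the strong limit of $s_{p_k}s_{p_k}^*$, we have $Y_p^*Y_p=\Delta_p$. For a word $v$ of length $k$, the operator $\rho(\{p\})s_v$ equals $s_{p_k}\rho(\{{}_kp\})$ if $v=p_k$, and is zero otherwise. Hence
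\[\rho(\{p\})\fH_k=s_{p_k}Y_{{}_kp}\fH.\]
These subspaces increase and have dense union in $\scrH(p)$, which gives the dimension formula.

Let $p=w^\infty$. Then $s_w^*$ commutes with $\rho(\{p\})$ and restricts to a unitary $U$ of $\scrH(p)$. So $Y_pA_w=UY_p$, and $\|Y_p\xi\|=\lim_k\|A_w^k\xi\|$. The displayed subspace for $k=j|w|$ is $U^{-j}Y_p\fH$, which gives the density condition.
\end{proof}

\subsection{Decomposition and complete invariants}

\begin{proof}[Proof of Theorem \ref{theo:C}]
We first express $\sigma$ through the models of Construction \ref{con:model}. Put $\scrH^\circ=\rho(\cC\setminus(Z^-\cup Z^+))\scrH$. This subspace is invariant under $\cO$, and the powers of $s_0^*,s_1^*$ tend strongly to zero on it. For $\ep=0,1$ the formula
\[\delta_{v\ep^\infty}\ot\xi\mapsto s_vU_\ep^{|v|}\xi,\qquad\xi\in\scrH(\ep^\infty),\]
does not depend on the choice of $v$, because $s_\ep U_\ep\xi=\xi$. It identifies $\kappa_{Z^-,U_1}\oplus\kappa_{Z^+,U_0}$ with the representation of $\cO$ on $(\scrH^\circ)^\perp$.

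Put $\scrL=\scrH(1^\infty)\oplus\scrH(0^\infty)$ and $(u_-,u_+)=(U_1\oplus1,1\oplus U_0)$. Comparing Example \ref{ex:shift} with \eqref{eq:model} shows that $\sigma=\sigma_0\oplus\sigma_1$, where:
\begin{itemize}
\item $\sigma_0$ is the model of degree zero on $\scrL$ with $u_{0,\pm}=u_\pm$;
\item $\sigma_1$ is the model of degree one with $\scrK_\varnothing=\scrH^\circ$, $\scrK_{\{1\}}=\scrL$, $u_{1,\pm}=u_\pm$ and $u_{0,\pm}=1$.
\end{itemize}

Proof of (1). By this description, the support measure of $\sigma$ is the image of $\rho$ under the map that sends the two constant rays to $\varnothing$, and any other ray to the singleton formed by its binary value. This map has finite fibres. So $\sigma_a$ acts on $\bigoplus_p\scrH(p)$, and $\sigma_d$ acts on the orthogonal complement, which is a diffuse representation of $\cO$.

The group $F$ permutes the spaces $\scrH(p)$. Hence $\sigma_a\cong\bigoplus_p\Ind_{F_p}^F\theta_p$, where $\theta_p$ is the action of $F_p$ on $\scrH(p)$. If $p$ is aperiodic, every element of $F_p$ is trivial near $p$. So $\theta_p$ is trivial, of dimension $m(p)$ by Lemma \ref{lem:atoms}. If $p=vw^\infty$ with $w$ prime, an element $g\in F_p$ is given near $p$ by a replacement $vw^jx\mapsto vw^kx$, and $\ell(g,p)=(j-k)|w|$. For $\xi\in\scrH(w^\infty)$ we get
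\[\sigma(g)s_v\xi=s_vs_w^k(s_w^*)^j\xi=s_vU_w^{j-k}\xi,\]
which is the stated formula.

Proof of (2). By Theorem \ref{theo:A} and the description above, the class of $\sigma$ determines the pair $(u_-,u_+)$ and the representation of $\cO$ on $\scrH^\circ$. The latter determines its own diffuse part. By Lemma \ref{lem:atoms} it also determines $m(p)$ for aperiodic $p$, and $U_w$ for prime $w$ of length at least two.

Conversely, by the proof of (1), these last three invariants determine the action of $F$ on $\scrH^\circ$. By the description above, $(u_-,u_+)$ determines the action on $(\scrH^\circ)^\perp$.

Proof of (3). The identity is necessary by \eqref{eq:vanish} with $N=1$. Suppose that $\pi$ satisfies it. Then $\pi$ has degree at most one, so $\pi=\pi_0\oplus\pi_1$. The elements $f_{i,-}$ and $f_{i,+}$ have disjoint supports in $\cC$. Therefore $(u_{0,-}-1)(u_{0,+}-1)=0$ in $R(\pi_0)$, and $(u_{1,-}-1)(u_{1,+}-1)=0$ on the summand $\scrK_{\{1\}}$ of $R(\pi_1)$.

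Applying the identity to $f_{0,\pm}$ and the elements of $\Gamma_{J_1}$ gives $(\pi(f_{0,\pm})-1)Q_{J_1}=0$. In degree one we have $E(W)\leq Q_{J_1}$, so $u_{0,\pm}=1$ in $R(\pi_1)$. The summand of $\pi_1$ given by $\scrK_\varnothing$ is thus a P-representation.

Any commuting unitaries $u_\pm$ with $(u_--1)(u_+-1)=0$ have the form $(U\oplus1,1\oplus U')$ with respect to $\ker(u_+-1)$ and its orthogonal complement. By the description above, $\pi_0$ and the remaining summand of $\pi_1$ are therefore each contained in a P-representation of the form $\kappa_{Z^-,U}\oplus\kappa_{Z^+,U'}$. A direct sum of P-representations is a P-representation, so the proof is complete.
\end{proof}

\begin{remark}
The finite-dimensional statement of \cite[Theorem A]{BW23} can be recovered as follows. If $\xi\in\scrH(p)$, the distance from $s_{p_k}^*\xi$ to $\fH$ tends to zero, because $s_{p_k}^*\fH_k\subset\fH$. For aperiodic $p$ these vectors are pairwise orthogonal and have norm $\|\xi\|$. So $\dim\fH<\infty$ forces $m(p)=0$. The shift permutes the periodic rays, so $\bigoplus_ps_{p_k}^*$ is an isometry of $\bigoplus_{p\text{ periodic}}\scrH(p)$. For large $k$ it moves any finite orthonormal family close to $\fH$. Hence $\sum_w|w|\dim\scrH(w^\infty)\leq\dim\fH$, where $w$ runs over the prime words up to cyclic permutation.
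\end{remark}

\begin{remark}
The representation $\sigma$ is weakly mixing if and only if neither $A$ nor $B$ has an eigenvalue of modulus one. Indeed, by (G1) a finite-dimensional sub-representation lies in $\sigma_0$, so a non-zero one exists exactly when $U_0$ or $U_1$ has an eigenvector. If $A\xi=c\xi$ with $|c|=1$ and $\xi\neq0$, then $Y\xi$ is an eigenvector of $U_0$. If $U_0\zeta=c\zeta$ with $\zeta\neq0$, then $Y^*\zeta\neq0$ by the density condition, and $A^*Y^*\zeta=\bar cY^*\zeta$. Since $A$ is a contraction, $AY^*\zeta=cY^*\zeta$. The same argument applies to $B$.

In finite dimensions this agrees with the criterion $A^k,B^k\to0$ of \cite[Corollary B]{BW23} and \cite{BW26}. In infinite dimensions that criterion is sufficient but not necessary: take for $A$ the bilateral shift and $B=0$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Birget} J.-C. Birget, \emph{The groups of Richard Thompson and complexity}, Internat. J. Algebra Comput. \textbf{14} (2004), 569--626.

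\bibitem{BJ} A. Brothier and V. F. R. Jones, \emph{Pythagorean representations of Thompson's groups}, J. Funct. Anal. \textbf{277} (2019), 2442--2469.

\bibitem{BW23} A. Brothier and D. Wijesena, \emph{Decomposition of Pythagorean representations of R.~Thompson's groups}, arXiv:2302.04458.

\bibitem{BW24} A. Brothier and D. Wijesena, \emph{Irreducible Pythagorean representations of R.~Thompson's groups and of the Cuntz algebra}, Adv. Math. \textbf{454} (2024), 109871.

\bibitem{BW25} A. Brothier and D. Wijesena, \emph{Jones' representations of R.~Thompson's groups not induced by finite-dimensional ones}, Ann. Inst. Fourier \textbf{75} (2025), 2677--2716.

\bibitem{BW26} A. Brothier and D. Wijesena, \emph{Atomic representations of R.~Thompson's groups and Cuntz's algebra}, Doc. Math. \textbf{31} (2026), 355--383.

\bibitem{CFP} J. W. Cannon, W. J. Floyd and W. R. Parry, \emph{Introductory notes on Richard Thompson's groups}, Enseign. Math. \textbf{42} (1996), 215--256.

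\bibitem{Cuntz} J. Cuntz, \emph{Simple C*-algebras generated by isometries}, Comm. Math. Phys. \textbf{57} (1977), 173--185.

\bibitem{DHJ} D. E. Dutkay, J. Haussermann and P. E. T. Jorgensen, \emph{Atomic representations of Cuntz algebras}, J. Math. Anal. Appl. \textbf{421} (2015), 215--243.

\bibitem{Gar} \L. Garncarek, \emph{Analogs of principal series representations for Thompson's groups $F$ and $T$}, Indiana Univ. Math. J. \textbf{61} (2012), 619--626.

\bibitem{HO} U. Haagerup and K. K. Olesen, \emph{Non-inner amenability of the Thompson groups $T$ and $V$}, J. Funct. Anal. \textbf{272} (2017), 4838--4852.

\bibitem{Jones} V. F. R. Jones, \emph{Some unitary representations of Thompson's groups $F$ and $T$}, J. Comb. Algebra \textbf{1} (2017), 1--44.

\bibitem{LBMB18} A. Le Boudec and N. Matte Bon, \emph{Subgroup dynamics and C*-simplicity of groups of homeomorphisms}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{51} (2018), 557--602.

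\bibitem{LBMB20} A. Le Boudec and N. Matte Bon, \emph{A commutator lemma for confined subgroups and applications to groups acting on rooted trees}, arXiv:2006.08677.

\bibitem{Mackey} G. W. Mackey, \emph{Induced representations of locally compact groups I}, Ann. of Math. \textbf{55} (1952), 101--139.

\bibitem{MB} N. Matte Bon, \emph{Rigidity properties of full groups of pseudogroups over the Cantor set}, arXiv:1801.10133.

\bibitem{Nek} V. Nekrashevych, \emph{Cuntz--Pimsner algebras of group actions}, J. Operator Theory \textbf{52} (2004), 223--249.

\bibitem{NFBK} B. Sz.-Nagy, C. Foias, H. Bercovici and L. K\'erchy, \emph{Harmonic analysis of operators on Hilbert space}, second edition, Springer, 2010.

\bibitem{VGG} A. M. Vershik, I. M. Gelfand and M. I. Graev, \emph{Representations of the group of diffeomorphisms}, Russian Math. Surveys \textbf{30} (1975), no.~6, 1--50.

\end{thebibliography}

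\end{document}
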